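\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\dig}{dig}

\title[Ramification jumps and the Hurwitz bound for $p$-groups]
{Ramification jumps of big actions and the exact asymptotic Hurwitz bound for $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

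\begin{abstract}
A $p$-group $G$ acting on a curve of genus $g$ in characteristic $p$ can have order
quadratic in $g$. We determine the exact asymptotic bound for $|G|/g$ when the number
$d\ge2$ of generators is fixed and $p\geq 7$. With $q=p^d$, it is $\sqrt q-1$ for even
$d$ and $2q(q-1)/((q+1)\sqrt{pq}+3q+1)$ for odd $d$. The proof relates the base $p$
digits of the ramification jumps of a Harbater--Katz--Gabber cover to brackets in the
Lie algebra of $G$, in arbitrary nilpotency class. The two constants come from the two
affine root systems of rank two. As applications we obtain the best asymptotic bound for
$p$-groups of $\F_q$-automorphisms, and the least possible ramification of an infinite
totally ramified pro-$p$ extension of $\F_q((t))$.
\end{abstract}

\thanks{{\bf keywords:} Automorphisms of curves, Hurwitz bound, big actions,
Harbater--Katz--Gabber covers, ramification jumps, Serre relations.}
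\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p\ge5$, $X$ is a
smooth projective connected curve of genus $g_X\ge2$ over $k$, and $G$ is a $p$-subgroup
of $\Aut(X)$.

Hurwitz's linear bound fails for such groups. Stichtenoth \cite{St} proved that $|G|$ is
at most quadratic in $g_X$, and that quadratic growth occurs. Nakajima \cite{Na} showed
that a linear bound survives if the $p$-rank is positive. Lehr and Matignon \cite{LM}
called $(X,G)$ a \emph{big action} if $|G|>\frac{2p}{p-1}g_X$. Big actions near the
quadratic extreme have been classified \cite{LM,MR,Ro}, and so have the curves with a
large $p$-group whose full automorphism group fixes no point \cite{GK,Ta}. Much less is
known when $G$ is far from abelian. Matignon and Rocher \cite{MR} obtained examples from
ray class fields, and Chr\'etien and Matignon \cite{CM} found the first ones with
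non-abelian derived group.

For a big action, $X\to X/G$ is a Harbater--Katz--Gabber cover (HKG-cover): the quotient
is $\mathbb P^1$ and only one point ramifies. The ratio $|G|/g_X$ is therefore governed
by the jumps of a single ramification filtration. Karanikolopoulos and Kontogeorgis
\cite{KK} took up the problem of finding these jumps for non-abelian $G$, with big
actions as a main application, and approached it through pole numbers. Their problem is
our starting point. We approach it through the lower central series, and do not use
their results.

By \cite{LM,MR}, a big action of a group with $d$ generators satisfies
$|G|\le 2p^{d/2}g_X+p^d$. So for fixed $d$ there is again a linear bound, and one can ask
for the constant that takes the place of Hurwitz's $84$. To our knowledge, even the
existence of big actions of arbitrarily large genus with $d$ fixed is not in the
literature. This article has two aims:
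\begin{enumerate}
\item[(I)] To control the jumps of a big action by the structure of the group. We show
that each base $p$ digit of the largest upper jump imposes relations on the Lie algebra
of $G$.
\item[(II)] To compute the constant. For $p\geq7$, $d\ge2$ and $q=p^d$ we prove that, as
$G$ ranges over the $p$-groups with $d$ generators,
\[
\limsup_{g_X\to\infty}\frac{|G|}{g_X}=
\begin{cases}
\sqrt q-1 & \text{if $d$ is even},\\[1mm]
\dfrac{2q(q-1)}{(q+1)\sqrt{pq}+3q+1} & \text{if $d$ is odd}.
\end{cases}
\]
\end{enumerate}

The same limit holds for all $p$-groups of $\F_q$-automorphisms of curves over $\F_q$.
For these, Stichtenoth, Xing and Xing \cite{SXX} recently proved the bound
$|G|\le\frac{2pq}{p-3}(g_X-1)$, valid in every genus. The number $\sqrt q-1$ is also the
Drinfeld--Vl\u adu\c t bound for rational points \cite{DV}. That bound cannot be applied
here, since our curves need not be defined over a finite field.

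The closest earlier work on (I) is that of Abrashkin \cite{Ab}. For groups of nilpotency
class less than $p$, he described the ramification filtration by brackets of Frobenius
conjugates; see \cite{GS} for class two. The shape of our Theorem \ref{digits} is
suggested by his formula. We need groups of unbounded class, and our proof is a different
one. It measures jumps by Taylor expansions, an idea underlying \cite{AS}, and combines
this with an approximation lemma of Ax \cite{Ax}. The relations that we find lead to the
Serre presentations of types $A_1^{(1)}$ and $A_2^{(2)}$. The corresponding loop algebras
are familiar from the theory of thin $p$-groups \cite{CMNS}. The extremal curves are
pull-backs of the Lang isogeny of a loop group, following the way in which Nori \cite{No}
constructed covers of the affine line.

\begin{remark}
The formula in (II) is also proved for $p=5$ and $d$ even. We do not determine the
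constant for $p=5$ and $d$ odd, nor in characteristics $2$ and $3$.
\end{remark}

Section \ref{sec:def} fixes notation and states the results. Section \ref{sec:taylor}
develops the Taylor expansions, and Section \ref{sec:jumps} uses them to compute jumps.
In Section \ref{sec:lie} we analyse the resulting Lie algebras. Section \ref{sec:ex}
constructs the extremal covers, and Section \ref{sec:app} contains the applications.

\section{Definitions and main results}\label{sec:def}

\subsection{Ramification filtration}
Put $K=k((1/z))$. For a finite Galois $p$-extension $L/K$ with group $G$, we write $G_i$
and $G^v$ for the ramification groups in lower and upper numbering \cite[Ch.~IV]{Se}.
Unless stated otherwise, \emph{jump} means upper jump. The jumps lie in $\Z[1/p]$ and are
at least $1$. For positive $\gamma\in\Z[1/p]$, we denote by $\dig_j(\gamma)$ the
coefficient of $p^{-j}$ in the base $p$ expansion of $\gamma$.

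\subsection{HKG-covers and big actions}
By an HKG-cover we mean a Galois cover $X\to\mathbb P^1_z$ which is \'etale over the
affine line and whose group $G$ is a $p$-group. It is totally ramified over $\infty$. Its
completion there is an extension $L/K$ as above, and every such extension arises in this
way \cite{Ha,Ka}. The formulas of Hurwitz and Hilbert give
\begin{equation}\label{genus}
2g_X=\sum_{i\ge2}(|G_i|-1)=\int_1^\infty\big(|G|-[G:G^v]\big)\,dv .
\end{equation}

\begin{proposition}[{\cite[Prop.~8.5]{LM}, \cite[\S2]{MR}}]\label{big}
If $(X,G)$ is a big action, then $X\to X/G$ is an HKG-cover, and $G_2$ is the Frattini
subgroup of $G$.
\end{proposition}

\subsection{The Lie algebra}\label{sub:lie}
Suppose that all jumps of $G=\Gal(L/K)$ are less than $2$. Let $G=C_1\supset
C_2\supset\cdots$ be the lower central series, with
$[\sigma,\rho]=\sigma^{-1}\rho^{-1}\sigma\rho$. Put $\fl_n=C_n/C_{n+1}$ and $V=\fl_1$. By
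the Hasse--Arf theorem $V$ has no jump other than $1$, so it is elementary abelian. Hence
all $\fl_n$ are $\F_p$-vector spaces, and
\[
\fg=\bigoplus_{n\geq1}\fg_n,\qquad \fg_n=\fl_n\otimes_{\F_p}k,
\]
is a Lie algebra generated by $\fg_1$. Let $\phi$ be its semilinear automorphism induced
by $a\mapsto a^{1/p}$ on $k$.

Each character $\mu\in V^*$ is given by an Artin--Schreier equation $y^p-y=a_\mu z$, with
a unique $a_\mu\in k$. The map $\mu\mapsto a_\mu$ is $\F_p$-linear and injective.

\begin{definition}
Let $e_0\in\fg_1$ be the element with $\mu(e_0)=a_\mu$ for all $\mu\in V^*$. Put
$e_j=\phi^j(e_0)$ for $j\in\Z$.
\end{definition}

By the Moore determinant, any $\dim V$ consecutive $e_j$ form a basis of $\fg_1$. Long
brackets are left-normed: $[a,b,c]=[[a,b],c]$.

\subsection{Main results}

\begin{theorem}\label{digits}
Suppose that all jumps of $G$ are less than $2$. Let $1\le j_1\le\dots\le j_n$ be
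integers, no value occurring $p$ or more times. If $[e_0,e_{j_1},\dots,e_{j_n}]\ne0$ in
$\fg$, then the largest jump of $G$ is at least $1+p^{-j_1}+\dots+p^{-j_n}$.
\end{theorem}

For the remaining results we fix $d\ge2$, and \emph{we assume $p\ge7$ if $d$ is odd}. Put
$q=p^d$, $m=\lfloor d/2\rfloor$ and
\[
\delta=\frac{2}{\sqrt q-1}\quad(d\text{ even}),\qquad
\delta=\frac{(q+1)\sqrt{pq}+3q+1}{q(q-1)}\quad(d\text{ odd}).
\]
The base $p$ expansions of these numbers are, respectively,
\begin{equation}\label{expansion}
\delta=\sum_{i\ge1}2p^{-im},\qquad
\delta=p^{-m}+3p^{-d}+\sum_{i\ge1}\big(2p^{-m-id}+4p^{-(i+1)d}\big).
\end{equation}

\begin{theorem}\label{threshold}
\begin{enumerate}
\item For every $v<1+\delta$ there is a constant $C=C(q,v)$ such that $[G:G^v]\le C$ for
every HKG-cover whose group $G$ can be generated by $d$ elements.
\item There are HKG-covers of arbitrarily large degree whose groups can be generated by
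$d$ elements and whose jumps are all at most $1+\delta$. They are defined over $\F_q$,
together with the group action.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{hurwitz}
As $(X,G)$ ranges over all curves $X$ over $k$ and all $p$-groups $G\subset\Aut(X)$ that
can be generated by $d$ elements,
\[
\limsup_{g_X\to\infty}\frac{|G|}{g_X}=\frac2\delta .
\]
\end{theorem}

Theorem \ref{digits} is proved in Section \ref{sub:digits}. The two parts of Theorem
\ref{threshold} are proved in Sections \ref{sub:finite} and \ref{sec:ex}, and Theorem
\ref{hurwitz} in Section \ref{sub:hurwitz}.

\section{Taylor expansions in totally ramified extensions}\label{sec:taylor}

Let $\deg$ be minus the valuation of $\bar K$, normalized by $\deg z=1$. We write $O(a)$
for an element of degree at most $a$. If $h=O(a)$ and $a\in\Z[1/p]$, the
\emph{coefficient of $z^a$} in $h$ is the residue of $z^{-a}h$ in $k$.

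In this section $M/K$ is a finite Galois $p$-extension of degree $D$, with largest lower
jump $b$ and largest upper jump $v$. We set $b=v=0$ if $M=K$, and we put $\beta=b/D$.

The substitution $z\mapsto z(1+\eta)$ defines a homomorphism $K\to K[[\eta]]$. By
separability it extends uniquely to a homomorphism $\tau:M\to M[[\eta]]$ which is the
identity modulo $\eta$. Taking $p$-th roots, we extend $\tau$ to the perfect closure
$M^{\rm perf}$, and write
\[
\tau(h)=\sum_{r\in\Z[1/p],\ r\ge0}\theta_r(h)\,\eta^r .
\]
The operators $\theta_r$ commute with $\Gal(M/K)$ and are compatible with enlarging $M$.
They satisfy $\theta_r(h^{1/p})=\theta_{pr}(h)^{1/p}$. On $K^{\rm perf}$ they multiply
each term $z^\gamma$ of a series by an element of $\F_p$. By Lucas' theorem,
\begin{equation}\label{lucas}
\theta_{p^{-j}}(z^\gamma)=\dig_j(\gamma)\,z^\gamma\qquad(\gamma>0).
\end{equation}

\begin{lemma}\label{growth}
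For $h\in M$ and an integer $n\ge1$ we have $\deg\theta_n(h)\le\deg h-\beta+nv$. Equality
holds if $n=1$ and $p\nmid v_M(h)$. In particular $\deg\theta_r(h)\le\deg h+rv$ for all
$h\in M^{\rm perf}$ and all $r$.
\end{lemma}

\begin{proof}
Write $M=k((t))$ and $1/z=P(t)$. The series $\Xi(s)=P(t(1+s))/P(t)-1$ lies in
$\mathcal O_M[[s]]$ and reduces to $s^D$. It vanishes at the $D$ points
$s_\sigma=\sigma(t)/t-1$. By Weierstrass preparation it is a unit times
$\prod_\sigma(s-s_\sigma)$.

For $\sigma\ne1$ we have $\deg s_\sigma\ge-\beta$, and Herbrand's function gives
$v=\beta-\sum_{\sigma\ne1}\deg s_\sigma$. Hence $z^v\,\Xi(z^{-\beta}s)$ has integral
coefficients and a unit as linear coefficient. The solution of $\Xi(s)=(1+\eta)^{-1}-1$
therefore has the form $s=z^{-\beta}S(z^v\eta)$, where $S$ has the same two properties
and $S(0)=0$.

For $h=\sum c_it^i$ we have $\tau(h)=\sum_jh_js^j$, with $h_j=\sum_i\binom ijc_it^i$.
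Here $\deg h_j\le\deg h$, with equality for $j=1$ if $p\nmid v_M(h)$. The lemma follows.
\end{proof}

Every Artin--Schreier class of $M$ has a \emph{reduced} representative, which is either
zero or has a pole of order $n$ prime to $p$. The \emph{jump} $\kappa(f)$ of the class of
$f$ is $0$ or $\varphi_{M/K}(n)$, respectively. If $M'/K$ is Galois and $M'/M$ is
elementary abelian, then the largest jump of $M'/K$ is the maximum of $v$ and the jumps
of the classes that define $M'/M$. For $f\in M$ put
\[
F_N(f)=\sum_{i=0}^N\theta_1\big(f^{1/p^i}\big).
\]
The map $F_N$ is additive and Galois equivariant. Below, $o(1)$ refers to $N\to\infty$.

\begin{lemma}\label{FN}
Let $a\ge v$.
\begin{enumerate}
\item For $h\in M$ we have $F_N(h^p-h)=-\theta_{p^N}(h)^{1/p^N}=O(a+o(1))$.
\item If $f$ is reduced and $\kappa\ge\max(\kappa(f),a)$, then $F_N(f)=O(\kappa)$, and
$\theta_rF_N(f)=O(a+r\kappa)$ for every $r=p^{-j}$ with $j\geq1$.
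\item If $f$ is reduced and $\kappa(f)>a$, then $F_N(f)$ has degree $\kappa(f)$, and its
leading coefficient is that of $\theta_1(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the sum telescopes and $\theta_1(h^p)=0$; then apply Lemma \ref{growth}.

For reduced $f$, the number $\deg f-\beta$ equals $\kappa(f)-v$ if $\kappa(f)>v$, and is
at most $0$ otherwise. So Lemma \ref{growth} gives
\[
\deg\theta_1\big(f^{1/p^i}\big)\le v+(\kappa-v)p^{-i}\le a+(\kappa-a)p^{-i},
\]
and also $\deg\theta_1(f)=\kappa(f)$ when $\kappa(f)>v$. This proves (3) and the first
half of (2). The terms of $F_N(f)$ with $i<j$ lie in $M^{1/p^i}$, so $\theta_r$ kills
them. The other terms have degree at most $a+(\kappa-a)r$, and $\theta_r$ raises degrees
by at most $ra$.
\end{proof}

\begin{definition}
Let $\gamma\in\Z[1/p]$ with $\gamma>v$, and let $\kappa(f)\le\gamma$. We denote by
$\lc_\gamma(f)$ the coefficient of $z^\gamma$ in $F_N(f)$ for large $N$.
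\end{definition}

By Lemma \ref{FN}, $\lc_\gamma(f)$ depends only on the class of $f$ and is additive. It
is nonzero exactly when $\kappa(f)=\gamma$. It does not change if $M$ is replaced by a
larger extension whose jumps are less than $\gamma$. It is a version of Kato's refined
Swan conductor \cite{Kato}.

\begin{lemma}[Ax \cite{Ax}]\label{ax}
Let $h\in M^{\rm perf}$ satisfy $\sigma h-h=O(a)$ for all $\sigma\in\Gal(M/K)$. For every
$\varepsilon>0$ there is $S\in K^{\rm perf}$ with $h=S+O(a+\varepsilon)$.
\end{lemma}

\begin{proof}
A high $p$-power root $\lambda$ of an element of trace $1$ has trace $1$ and degree at
most $\varepsilon$. Take $S=\operatorname{Tr}(\lambda h)$. Then
$S-h=\sum_\sigma\sigma(\lambda)(\sigma h-h)$.
\end{proof}

\section{Computing jumps}\label{sec:jumps}

In this section all jumps of $G=\Gal(L/K)$ are less than $2$, and we use the notation of
Section \ref{sub:lie}. A linear form $\chi\in\fl_n^*$ defines an Artin--Schreier class of
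$L^{C_n}$, so we may write $\kappa(\chi)$ and $\lc_\gamma(\chi)$. We extend $\chi$
linearly to $\fg_n$.

By the definition of $e_0$ there is $\xi\in V\otimes L^{C_2}$ with $\xi^{(p)}-\xi=ze_0$
and $\sigma\xi=\xi+\bar\sigma$. Here $\bar\sigma$ is the image of $\sigma$ in $V$, and
exponents in parentheses act on coordinates. Iteration gives
\begin{equation}\label{xi}
\xi^{(1/p^N)}=\xi-\sum_{j=1}^Nz^{p^{-j}}e_j .
\end{equation}
The coordinates of this vector are $O(p^{-N-1})$.

\subsection{Nilpotency class two}

\begin{lemma}\label{two}
Let $0\ne\chi\in\fl_2^*$, and let $j\ge1$ be minimal with $\chi([e_0,e_j])\ne0$. Then
$\kappa(\chi)=1+p^{-j}$ and $\lc_{1+p^{-j}}(\chi)=\chi([e_0,e_j])$. Moreover
$C_n^p\subset C_{n+2}$ for all $n$.
\end{lemma}

\begin{proof}
Let $M=L^{C_2}$ and $B=\chi([\cdot,\cdot])$, and put $f=\frac12zB(e_0,\xi)\in M$. We have
$\tau(\xi)=\xi-\sum_{i\ge0}(z\eta)^{p^i}e_{-i}$. Hence $\theta_1(f)=f$, and
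$\theta_1(f^{1/p^i})=\frac12B(e_0,e_i)z^{1+p^{-i}}$ for $i\ge1$. With \eqref{xi} this
gives
\[
F_N(f)=\sum_{i=1}^NB(e_0,e_i)\,z^{1+p^{-i}}+O(1+o(1)).
\]
So $f$ has the jump and the leading coefficient that are claimed for $\chi$.

Let $y^p-y=f$. Each $\sigma\in V$ lifts to $M(y)$ by $y\mapsto y+\frac12B(\xi,\sigma)$.
These lifts have order dividing $p$, and the commutator of the lifts of $\sigma$ and
$\rho$ is $y\mapsto y+B(\sigma,\rho)$. The difference of the classes of $\chi$ and $f$
therefore defines an abelian extension of $K$, whose jumps are less than $2$. By the
Hasse--Arf theorem its only jump is $1$. So $\chi$ is represented by $f+cz$ with
$c\in k$, which proves the first assertion.

It follows also that $\chi(\sigma^p)=0$ for all $\sigma\in G$ and all $\chi$. Thus
$C_1^p\subset C_3$. Let $n\ge2$, and assume $C_{n-1}^p\subset C_{n+1}$. The abelian group
$C_n/C_{n+2}$ is generated by the $[\alpha,\sigma]$ with $\alpha\in C_{n-1}$ and
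$\sigma\in G$. Modulo $C_{n+2}$ we have
\[
1\equiv[\alpha^p,\sigma]\equiv[\alpha,\sigma]^p[\alpha,\sigma,\alpha]^{\binom p2}
\equiv[\alpha,\sigma]^p .
\]
Hence $C_n^p\subset C_{n+2}$.
\end{proof}

\subsection{Passing from one layer to the next}

\begin{lemma}\label{key}
Let $n\ge2$, and let $a<u<2$ with $u\in\Z[1/p]$. Suppose that the jumps of $G/C_n$ are at
most $a$ and those of $G/C_{n+1}$ are at most $u$. Let $\chi\in\fl_{n+1}^*$, and let
$r=p^{-j}\le u-a$ with $j\ge1$.
\begin{enumerate}
\item If $\kappa(\chi)>u+r$, then $\dig_j(\kappa(\chi))=0$.
\item If $\kappa(\chi)\le u+r$, then
$\dig_j(u+r)\,\lc_{u+r}(\chi)=\lc_u\big(\chi([\,\cdot\,,e_j])\big)$.
\end{enumerate}
In (2), $\lc_u$ is extended $k$-linearly to $\fl_n^*\otimes k$.
\end{lemma}

\begin{proof}
Let $M=L^{C_n}$. By Lemma \ref{two} the group $C_n/C_{n+2}$ is elementary abelian. So
$\chi$ extends to it, and we represent an extension by a reduced element $f\in M$. Put
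$\kappa=\max(\kappa(f),u)<2$. If one of $\kappa(f)$ and $\kappa(\chi)$ exceeds $u$, then
they are equal.

Let $(v_i)$ be a basis of $V$, with dual basis $(\mu_i)$. Represent
$\chi([\,\cdot\,,v_i])\in\fl_n^*$ by a reduced element $f_i\in M$. The classes of the
$f_i$ are $G$-invariant. Since $\sigma^{-1}\alpha\sigma=\alpha[\alpha,\sigma]$, the class
of $\sigma f$ is that of $f+\sum_i\mu_i(\sigma)f_i$. By Lemmas \ref{FN}(1) and \ref{ax},
there are $S_i\in K^{\rm perf}$, depending on $N$, such that
\[
F_N(f_i)=S_i+O(a+o(1)),\qquad
\sigma F_N(f)-F_N(f)=\sum_i\mu_i(\sigma)S_i+O(a+o(1)).
\]
For large $N$ we have $S_i=O(u)$, and the coefficient of $z^u$ in $S_i$ is $\lc_u(f_i)$.

Put $\xi_i=\mu_i(\xi)^{1/p^N}$, so that $\sigma\xi_i=\xi_i+\mu_i(\sigma)$. Applying Lemma
\ref{ax} to $F_N(f)-\sum S_i\xi_i$, we obtain
\begin{equation}\label{decomp}
F_N(f)=S+\sum_iS_i\xi_i+R,
\end{equation}
with $S\in K^{\rm perf}$, $R\in M^{\rm perf}$ and $R=O(a+o(1))$. In particular
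$F_N(f)=S+O(u+o(1))$.

We apply $\theta_r$ to \eqref{decomp}, with $N>j$. By Lemmas \ref{FN}(2) and
\ref{growth}, both $\theta_rF_N(f)$ and $\theta_rR$ are $O(a+r\kappa+o(1))$. Moreover
$a+r\kappa<u+r$, because $r(\kappa-1)<r\le u-a$.

By \eqref{xi}, for $0<r'\le r$ the element $\theta_{r'}(\xi_i)$ equals
$-\mu_i(e_l)z^{r'}$ if $r'=p^{-l}$ with $l\le N$, and is zero otherwise. The operators
$\theta_{r'}$ do not raise degrees on $K^{\rm perf}$. So the Leibniz rule gives
\[
\theta_r(S_i\xi_i)=-\mu_i(e_j)z^rS_i+O(u+r/p).
\]
For large $N$ we conclude that
\[
\theta_r(S)=z^r\sum_i\mu_i(e_j)S_i+(\text{an element of degree less than }u+r).
\]
The left side is computed termwise by \eqref{lucas}. Comparing the coefficients of
$z^{\kappa(\chi)}$ gives (1), and comparing those of $z^{u+r}$ gives (2).
\end{proof}

\subsection{Digits and brackets}\label{sub:digits}
Let $1<\gamma<2$. Write its base $p$ expansion, finite if possible, as
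$\gamma=1+p^{-j_1}+p^{-j_2}+\cdots$, where $j_1\le j_2\le\cdots$ and no value occurs $p$
or more times. Put
\begin{equation}\label{wn}
\gamma_n=1+\sum_{i<n}p^{-j_i},\qquad w_n=[e_0,e_{j_1},\dots,e_{j_{n-1}}]\in\fg_n .
\end{equation}

\begin{proposition}\label{layers}
Suppose that all jumps of $G$ are at most $\gamma$. For every $n\ge2$ for which
$\gamma_n$ is defined, there is $\epsilon_n\in\F_p^*$ such that all $\chi\in\fl_n^*$
satisfy
\[
\kappa(\chi)\le\gamma_n,\qquad \lc_{\gamma_n}(\chi)=\epsilon_n\,\chi(w_n).
\]
\end{proposition}

\begin{proof}
Since $\gamma<1+p^{1-j_1}$, the case $n=2$ follows from Lemma \ref{two}. Assume the
statement up to $n$. Then Lemma \ref{key} applies with $a=\gamma_{n-1}$, $u=\gamma_n$ and
any $j\ge j_{n-1}$.

Let $\chi\in\fl_{n+1}^*$, and suppose that $\gamma_{n+1}<\kappa(\chi)\le\gamma$. Then
$\kappa(\chi)$ has the same digits as $\gamma$ before position $j_n$, and a nonzero digit
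at position $j_n$. Its last nonzero digit is thus at a position $j\ge j_n$, and
$\kappa(\chi)>u+p^{-j}$. This contradicts Lemma \ref{key}(1). Hence
$\kappa(\chi)\le\gamma_{n+1}$. Now Lemma \ref{key}(2) with $j=j_n$ gives the formula,
with $\epsilon_{n+1}=\epsilon_n/\dig_{j_n}(\gamma_{n+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{digits}]
Take $\gamma=1+p^{-j_1}+\dots+p^{-j_n}$, so that $\gamma=\gamma_{n+1}$. If all jumps are
less than $\gamma$, then $\lc_\gamma$ vanishes on $\fl_{n+1}^*$. Proposition \ref{layers}
then gives $w_{n+1}=0$.
\end{proof}

\section{Lie algebras of covers with small jumps}\label{sec:lie}

\subsection{Two Serre presentations}
Let $(a,b)$ be $(2,2)$ or $(1,4)$, and assume $p>b+2$. Let $\fs(a,b)$ be the Lie algebra
over $k$ with generators $x,y$ and relations
\[
\ad_y^{a+1}x=\ad_x^{b+1}y=0 .
\]
We consider two infinite chains of elements. In each of them the two indicated operators
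are applied alternately:
\begin{align}
&x,\quad \ad_y^ax,\quad \ad_x^2\ad_y^ax,\quad \ad_y^a\ad_x^2\ad_y^ax,\ \dots
\label{chainx}\\
&y,\quad \ad_x^by,\quad \ad_y^2\ad_x^by,\quad \ad_x^b\ad_y^2\ad_x^by,\ \dots
\label{chainy}
\end{align}
Let $\fs_{i,j}$ be the component of degree $i$ in $x$ and $j$ in $y$. Its \emph{weight}
is $\omega=2i-bj$. The next lemma adapts to characteristic $p$ the usual proof that root
multiplicities are invariant under the Weyl group \cite{Kac}.

\begin{lemma}\label{serre}
\begin{enumerate}
\item Every nonzero component of nonzero weight is spanned by a term of \eqref{chainx},
of weight $\pm2$, or by a term of \eqref{chainy}, of weight $\pm b$.
\item Consider a quotient of $\fs(a,b)$ in which a term of \eqref{chainy} vanishes. If
$a=b=2$, assume that a term of \eqref{chainx} vanishes as well. Then the quotient is
nilpotent, of class bounded in terms of the degrees of these terms.
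\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lazard elimination, the ideal $\bigoplus_{j\ge1}\fs_{i,j}$ is generated by the
elements $y_i=\ad_x^iy$ for $0\le i\le b$. Its defining relations are $E^iR=0$ for
$i\geq0$. Here $R=\ad_{y_0}^ay_1$, and $E$ is the derivation with $Ey_i=y_{i+1}$ and
$Ey_b=0$.

Identify the span of the $y_i$ with the simple $\mathrm{SL}_2$-module of highest weight
$b$, so that $y_0$ has lowest weight and $E$ is the raising operator. Then
$\mathrm{SL}_2$ acts on the free Lie algebra on the $y_i$. The element $R$ is fixed by
the lower unipotent subgroup and has weight $-(b+2)$. The submodule that it generates is
spanned by the divided powers $E^{(i)}R$ with $i\le b+2$. Since $b+2<p$, this is the span
of the $E^iR$. So $\mathrm{SL}_2$ acts on $\bigoplus_i\fs_{i,j}$ for each $j\ge1$, with
raising operator $\ad_x$ and with weight $\omega$ on $\fs_{i,j}$.

In the same way $\mathrm{SL}_2$ acts on $\bigoplus_j\fs_{i,j}$ for each $i\ge1$, with
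raising operator $\ad_y$. The weight on $\fs_{i,j}$ is now $\omega'=2j-ai=-a\omega/2$.

Let $\fs_{i,j}\ne0$ have $\omega\ne0$ and $i+j>1$, so that $i,j\ge1$. If $\omega>0$, it
has the same dimension as $\fs_{i-\omega,j}$. If $\omega<0$, it has the same dimension as
$\fs_{i,j-\omega'}$. Either step lowers the total degree and changes the sign of
$\omega$. Repeating it, we reach $kx$ or $ky$. Hence $\dim\fs_{i,j}=1$ and
$|\omega|\in\{2,b\}$.

All weights of our $\mathrm{SL}_2$-modules are therefore less than $p$, so these modules
are semisimple \cite[II.5--II.6]{Ja}. Consequently $\ad_x^\omega$ maps $\fs_{i-\omega,j}$
bijectively onto $\fs_{i,j}$ if $\omega>0$ and $j\geq1$. The same holds for
$\ad_y^{\omega'}$. This proves (1), and shows that all terms of both chains are nonzero.

(2) Let $(a,b)=(1,4)$. Some term $w$ of \eqref{chainy} of weight $-4$ vanishes in the
quotient. The element $\ad_xw$ is nonzero in $\fs(1,4)$ and has weight $-2$, so it is a
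multiple of a term of \eqref{chainx}. Thus in both cases all late terms of both chains
vanish. Components of weight zero have total degree divisible by $2$ or by $3$. So by
(1), all elements of some bounded total degree vanish in the quotient. Since the algebra
is generated in degree one, this bounds the class.
\end{proof}

\subsection{Reduction to two generators}

\begin{proposition}\label{structure}
Suppose that $G$ can be generated by $d$ elements and has class at least $4$, and that
all its jumps are less than $1+\delta$. Let $\fm\subset\fg$ be the subalgebra generated
by $x=e_0$ and $y=e_m$, and put $\fm'=[\fm,\fm]$. Then:
\begin{enumerate}
\item $ke_{i+d}=ke_i$ for all $i$;
\item $[\fg,\fg]=\sum_i\phi^i(\fm')$, so that $\fm$ and $G$ have the same class;
\item $\fm$ is a quotient of $\fs(2,2)$ if $d$ is even, and of $\fs(1,4)$ if $d$ is odd.
\end{enumerate}
\end{proposition}

\begin{proof}
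By Theorem \ref{digits}, a bracket $[e_0,e_{j_1},\dots,e_{j_n}]$ of the kind considered
there vanishes whenever $\sum p^{-j_i}\ge\delta$. Every relation may be shifted by
$\phi$.

Let $j\ge1$ be minimal with $[e_0,e_j]\ne0$. Since $\delta<p^{1-m}$, we have $j\ge m$.
The vector $e_0$ commutes with the $2j-1$ consecutive vectors $e_{1-j},\dots,e_{j-1}$, so
$2j\le\dim V\le d$. Hence $j=m$. In other words,
\[
[e_i,e_j]=0\quad\text{for }|i-j|<m,\qquad c_i:=[e_i,e_{i+m}]\ne0 .
\]
The vectors $e_{i-m},\dots,e_{i+m}$ span $\fg_1$, so $[e_i,\fg_1]=kc_{i-m}+kc_i$. In
particular the $c_i$ span $\fg_2$. As $\fg_3\ne0$, no $c_i$ is central.

\smallskip
\emph{Case $d=2m$.} Here $\dim V=d$, and $e_i$ commutes with a hyperplane of $\fg_1$. So
$[e_i,\fg_1]=kc_i=kc_{i-m}$. The element $c_i$ commutes with $e_j$ for $i<j<i+m$, and
hence for all $j\not\equiv i\pmod m$. If $[e_i,e_j]\ne0$ for some $i\not\equiv j$, then
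$kc_i=kc_j$ is central, which is impossible. So vectors whose indices are incongruent
modulo $m$ commute.

Write $e_{2m}=\alpha x+\beta y+w$, with $w$ in the span of the $e_j$ and $e_{j+m}$ for
$0<j<m$. Then $w$ commutes with all these vectors. Since $c_j\neq0$, this forces $w=0$.
Also $\alpha\ne0$, because $c_m\ne0$. It follows that all $e_{im}$ lie in $kx+ky$. So
$\fg$ is the sum of the mutually commuting subalgebras $\phi^i(\fm)$, $0\le i<m$, which
gives (2).

Since $3p^{-m}\ge\delta$, we have $[e_0,e_m,e_m,e_m]=0$. By shifting, $\ad_v^2c_0=0$ for
$v=x,\,y,\,e_{2m}$. The first two of these relations give (3). They also show that the
degree four part of $\fm$, which is nonzero, is spanned by
$\ad_x\ad_yc_0=\ad_y\ad_xc_0$. The third relation now gives $2\alpha\beta=0$. So
$\beta=0$, which proves (1).

\smallskip
\emph{Case $d=2m+1$.} By \eqref{expansion}, $\delta<p^{-m}+4p^{-d}$. Hence $[c_0,e_j]=0$
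for $m\le j\le2m$. The same holds for $0<j<m$, since then $e_j$ commutes with $e_0$ and
$e_m$. So $c_i$ commutes with
\[
H_i=ke_{i+1}+\dots+ke_{i+2m}.
\]
As $c_i$ is not central, $\dim V=d$ and $H_i$ is a hyperplane. Let $\lambda_i$ be the
linear form with kernel $H_i$ and $\lambda_i(e_i)=1$. Any $d$ consecutive $\lambda_i$ are
independent, since their values on the corresponding $e_i$ form a unitriangular matrix.

Both $e_i$ and $e_{i+m}$ lie in $H_{i-m}$, so $[c_{i-m},c_i]=0$. Thus $c_i$ commutes with
$[e_i,\fg_1]$. Put $b_i=[c_i,e_i]$. For $v\in\fg_1$ we obtain, using the Jacobi identity,
\[
[c_i,v]=\lambda_i(v)\,b_i,\qquad [b_i,v]=\lambda_i(v)\,[b_i,e_i].
\]
Since $\fg_4\ne0$, all $[b_i,e_i]$ are nonzero. Therefore $b_0,\dots,b_{d-1}$ are
independent, and so are $c_0,\dots,c_{d-1}$.

On the other hand $e_{m+1},\dots,e_{2m}$ commute with each other. So
$\fg_2=\sum_{i=0}^m[e_i,\fg_1]$ is spanned by the $d$ elements $c_{-m},\dots,c_m$. We may
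thus write $c_d=\sum_{i=0}^{d-1}\alpha_ic_i$, and this gives
\[
\lambda_d\otimes b_d=\sum_{i=0}^{d-1}\alpha_i\,\lambda_i\otimes b_i .
\]
Comparing ranks, exactly one $\alpha_i$ is nonzero. It is $\alpha_0$, because
$\lambda_1,\dots,\lambda_d$ are independent. So $H_{i+d}=H_i$ for all $i$. Since
$ke_i=H_{i-1}\cap\dots\cap H_{i-2m}$, we obtain (1).

We have seen that $\ad_y^2x=0$. Also $[e_0,e_m,e_d,e_d,e_d,e_d]=0$, which by (1) means
$\ad_x^5y=0$. This proves (3).

For (2) it suffices to show that $\fm'$ is an ideal of $\fg$. We first check that $\fm'$
commutes with $c_{m+1}$ and with $c_m$. By (1), $H_{m+1}$ contains $x$ and $y$, which
settles $c_{m+1}$. Next, $x\in H_m$, and $[x,y]=c_0$ commutes with $y$ and with $c_m$. So
$x$ commutes with $\ad_y^ic_m$ for all $i$, which settles $c_m$.

Now let $1\le j\le2m$ with $j\ne m$. Then $[e_j,c_0]=0$, $[e_j,x]\in kc_{m+1}$ and
$[e_j,y]\in kc_m$. By induction on the degree, $e_j$ commutes with $\fm'$. These $e_j$
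generate $\fg$ together with $x$ and $y$, so $\fm'$ is an ideal.
\end{proof}

\subsection{Finiteness below $1+\delta$}\label{sub:finite}
From now on $\gamma_n$ and $w_n$ are given by \eqref{wn} with $\gamma=1+\delta$.

\begin{proof}[Proof of Theorem \ref{threshold}(1)]
Replacing $G$ by $G/G^v$, we may assume that all jumps are less than $v$. Since
$\dim\fl_n\le d^n$, it suffices to bound the class, and we may assume that it is at least
$4$. Choose $n_0$, depending only on $q$ and $v$, with $\gamma_{n_0}\ge v$. By Theorem
\ref{digits}, $w_n=0$ for all $n\ge n_0$.

We now compare \eqref{expansion} with the two chains, using Proposition
\ref{structure}(1). If $d$ is odd, then $w_5,w_7,w_{11},w_{13},\dots$ are the images of
the terms of \eqref{chainy} after the first, up to nonzero scalars. If $d$ is even, then
$w_1,w_3,w_5,\dots$ are likewise the images of the terms of \eqref{chainx}. In this case
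$\phi^m$ interchanges the lines $kx$ and $ky$, and so carries these elements to the terms
of \eqref{chainy}. In both cases Lemma \ref{serre}(2) bounds the class of $\fm$, which is
the class of $G$.
\end{proof}

For even $d$ the argument determines the whole filtration.

\begin{corollary}
Let $d$ be even, and let $G$ be as in Proposition \ref{structure}, of class $c$. Then the
jumps of $G$ are the first $c$ terms of the sequence
\[
1,\quad 1+q^{-1/2},\quad 1+2q^{-1/2},\quad 1+2q^{-1/2}+q^{-1},\quad
1+2q^{-1/2}+2q^{-1},\ \dots,
\]
that is, $\gamma_1,\dots,\gamma_c$. Moreover $G^{\gamma_n}=C_n$.
\end{corollary}

\begin{proof}
By Lemma \ref{serre}(1), the degree $n$ part of $\fm$ is spanned by $w_n$ and
$\phi^m(w_n)$ when $n$ is odd. The same follows for even $n$, since the weights $\pm4$ do
not occur. So the elements $\phi^i(w_n)$ span $\fg_n$. For $\chi\in\fl_n^*$ we have
$\chi(\phi w)=\chi(w)^{1/p}$, so $\chi(w_n)\ne0$ whenever $\chi\ne0$. By Proposition
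\ref{layers}, every nonzero $\chi\in\fl_n^*$ has jump $\gamma_n$. Hence $G^u\subset C_n$
for $u>\gamma_{n-1}$, and $G^{\gamma_n}C_{n+1}=C_n$. Descending induction on $n$ finishes
the proof.
\end{proof}

\section{The extremal covers}\label{sec:ex}

This section proves Theorem \ref{threshold}(2). Put $q_1=p^m$ and $q_2=p^{d-m}$. Let
$\rho=2$ if $d$ is even and $\rho=3$ if $d$ is odd. For $n\geq1$, let $U_n$ be the group
of matrices in $\mathrm{GL}_\rho(k[T]/T^n)$ that are upper unitriangular modulo $T$. It
is a connected unipotent group defined over $\F_p$. For $u\in U_n$, the matrix $u^{(p)}$
is obtained by raising the coefficients of the powers of $T$ to the $p$-th power.

Let $J$ be the upper triangular nilpotent Jordan block of size $\rho$. Let $J'$ be the
matrix with entry $T$ in position $(\rho,1)$ and zeros elsewhere. By Lang's theorem, the
equation
\[
u^{(q)}=u\,\exp(zJ')\exp(z^{q_1}J),\qquad u\in U_n,
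\]
defines an \'etale $U_n(\F_q)$-torsor over the affine $z$-line over $\F_q$, the group
acting on the left. Its connected component through the rational point $(z,u)=(0,1)$ is
geometrically connected. Let $X_n$ be the smooth completion of this component, and let
$\Gamma_n\subset U_n(\F_q)$ be its stabilizer. Then $X_n\to\mathbb P^1$ is an HKG-cover
with group $\Gamma_n$.

\begin{lemma}
We have $|\Gamma_n|\ge n$.
\end{lemma}

\begin{proof}
If $(1,u)$ is a point of $X_n$, then so is $(1,u^{(q)})$. Hence $\Gamma_n$ contains
$u^{(q)}u^{-1}=u\exp(J')\exp(J)u^{-1}$. This matrix has trace $\rho+T/(\rho-1)$, so its
$p^i$-th power has trace $\rho+T^{p^i}/(\rho-1)$. Its order is therefore at least $n$.
\end{proof}

We now view $u$ as a matrix of functions on $X_n$, and put $w=u^{(q_2)}\exp(-zJ)$. Then
\begin{equation}\label{system}
w^{(q_1)}=u\exp(zJ'),\qquad u^{(q_2)}=w\exp(zJ).
\end{equation}
The degree of such a matrix is defined as the largest degree of a coefficient of one of
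its entries.

\begin{lemma}\label{conj}
The matrices $uJ'u^{-1}$ and $wJw^{-1}$ have degree at most $\delta$.
\end{lemma}

\begin{proof}
Let $A$ be the larger of $\deg u$ and $\deg u^{-1}$, and define $B$ likewise for $w$.
From \eqref{system} we get $q_1B\le A+1$ and $q_2A\le B+\rho-1$. Hence
\[
A\le\frac{(\rho-1)q_1+1}{q-1},\qquad B\le\frac{q_2+\rho-1}{q-1}.
\]
If $d$ is even, both bounds equal $\delta/2$, and we are done.

Let $d$ be odd. Then $2A\le(4q_1+2)/(q-1)\le(q_2+3)/(q-1)<\delta$, which deals with
$uJ'u^{-1}$. Since $J'JJ'=0$, the equations \eqref{system} give
\begin{gather*}
(wJw^{-1})^{(q_1)}=uJu^{-1}+z\,u[J',J]u^{-1},\qquad (uJu^{-1})^{(q_2)}=wJw^{-1},\\
(u[J',J]u^{-1})^{(q_2)}=w\exp(zJ)\,[J',J]\,\exp(-zJ)\,w^{-1}.
\end{gather*}
The last matrix has degree at most $2B+3$, because $J\exp(\pm zJ)$ has degree $1$.
Therefore
\[
\deg(wJw^{-1})\le\frac1{q_1}\Big(1+\frac{2B+3}{q_2}\Big)
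\le\frac{q_2+3}{q}+\frac{2q_2+4}{q(q-1)}=\delta. \qedhere
\]
\end{proof}

\begin{proposition}
All jumps of $\Gamma_n$ are at most $1+\delta$, and $\Gamma_n$ can be generated by $d$
elements.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the ring of series $\sum a_i\eta^i$ with $\deg a_i\le i(1+\delta)$.
Put $P=\tau(u)u^{-1}$ and $Q=\tau(w)w^{-1}$. Since $\tau(z)=z+z\eta$, the equations
\eqref{system} give
\[
P=Q^{(q_1)}\exp(-z\eta\,uJ'u^{-1}),\qquad Q=P^{(q_2)}\exp(-z\eta\,wJw^{-1}).
\]
Here the Frobenius powers act on $\eta$ as well. By Lemma \ref{conj}, both exponentials
have coefficients in $\mathcal R$. We have $P\equiv Q\equiv1$ modulo $\eta$. If $P$ and
$Q$ have coefficients in $\mathcal R$ modulo $\eta^i$, the displayed equations show that
they do so modulo $\eta^{pi}$. So they have coefficients in $\mathcal R$.

The ring $\mathcal O$ of regular functions on the affine part of $X_n$ is generated by
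$z$ and the coefficients of $u$. Since $\tau(u)=Pu$, each $h\in\mathcal O$ satisfies
\[
\deg\theta_i(h)\le C_h+i(1+\delta),
\]
with a constant $C_h$ that does not depend on $i$.

Let $\kappa$ be the largest jump of $\Gamma_n$, and choose a nontrivial character of the
last ramification group $\Gamma_n^\kappa$. The cover is \'etale and affine away from
$\infty$. So this character is given by an equation $h^p-h=f$, with $h\in\mathcal O$ and
$f$ invariant under $\Gamma_n^\kappa$. By Lemma \ref{FN}, applied to the fixed field of
$\Gamma_n^\kappa$, the element $F_N(f)$ has degree $\kappa$ for large $N$. But
$F_N(f)=-\theta_{p^N}(h)^{1/p^N}=O(1+\delta+o(1))$. Hence $\kappa\le1+\delta$.

As in Section \ref{sub:lie}, the abelianization of $\Gamma_n$ now has the single jump
$1$. It therefore embeds in the residue field at infinity, which is $\F_q$. So $\Gamma_n$
can be generated by $d$ elements.
\end{proof}

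This completes the proof of Theorem \ref{threshold}.

\section{Applications}\label{sec:app}

\subsection{The Hurwitz bound}\label{sub:hurwitz}

\begin{proof}[Proof of Theorem \ref{hurwitz}]
We have $2/\delta\geq4>2p/(p-1)$. For the upper bound it is therefore enough to consider
big actions, and these are HKG-covers by Proposition \ref{big}. Let $1<v<1+\delta$. By
\eqref{genus} and Theorem \ref{threshold}(1), $2g_X\ge(v-1)(|G|-C)$. Thus
\[
|G|\le\frac{2g_X}{v-1}+C(q,v).
\]
Letting $v$ tend to $1+\delta$, we see that the limit superior is at most $2/\delta$.

For the covers of Section \ref{sec:ex}, the integral in \eqref{genus} gives
$2g_{X_n}\le\delta|\Gamma_n|$. The term $i=2$ of the sum gives
$2g_{X_n}\ge|\Gamma_n|/q-1$, so $g_{X_n}\to\infty$. Hence the limit superior equals
$2/\delta$.
\end{proof}

\subsection{Curves over finite fields}
Over $\F_q$ no hypothesis on the number of generators is needed.

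\begin{corollary}\label{finitefield}
As $X$ ranges over the smooth projective geometrically connected curves over $\F_q$, and
$G$ over all $p$-subgroups of $\Aut_{\F_q}(X)$, we have
$\limsup_{g_X\to\infty}|G|/g_X=2/\delta$.
\end{corollary}

\begin{proof}
Suppose that $(X,G)$ is a big action. Its fixed point is unique, hence rational. So
$G/G_2$ embeds in $\F_q$, and by Proposition \ref{big} the group $G$ can be generated by
$d$ elements. Theorem \ref{hurwitz} gives the upper bound. The curves $X_n$ give the
lower bound.
\end{proof}

\begin{remark}
Consider curves over $\F_q$ on which a $p$-group of $\F_q$-automorphisms is transitive on
all rational points but one. The Hermitian, Suzuki and Ree curves are the classical
examples of this situation. By Corollary \ref{finitefield}, such curves have at most
$(2/\delta+o(1))g_X$ rational points. For odd $d$ we have
$2/\delta<2\sqrt{q/p}<\sqrt q-1$, so they cannot approach the Drinfeld--Vl\u adu\c t
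bound.
\end{remark}

\subsection{Local fields}

\begin{corollary}
Let $E$ be a local field with residue field $\F_q$. Assume that $E$ has characteristic
$p$, or that it is ramified over $\mathbb Q_p$. Then $E$ has an infinite totally ramified
Galois pro-$p$ extension with all upper jumps at most $v$ if and only if $v\ge1+\delta$.
\end{corollary}

\begin{proof}
We may assume $v<2$. By Deligne \cite{De}, the quotient of the absolute Galois group of
$E$ by its ramification group of upper index $2$ depends, as a filtered group, only on
the ring $\mathcal O_E/\mathfrak p_E^2$. This ring is $\F_q[t]/t^2$, so we may take
$E=\F_q((1/z))$.

The curves $X_n$ form a tower, and its completion at infinity is an extension of the
required kind for $v=1+\delta$.

Conversely, let $G$ be the group of a finite totally ramified Galois $p$-extension of $E$
with all jumps at most $v<1+\delta$. Its abelianization has no jump other than $1$, so it
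embeds in $\F_q$. Thus $G$ can be generated by $d$ elements. Extending the residue field
to $\bar\F_q$ changes neither $G$ nor its filtration. So Theorem \ref{threshold}(1),
applied to a number strictly between $v$ and $1+\delta$, bounds $|G|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Abbes and T. Saito, \emph{Ramification of local fields with imperfect
residue fields}, Amer. J. Math. \textbf{124} (2002), 879--920.

\bibitem{Ab} V. A. Abrashkin, \emph{Ramification filtration of the Galois group of a
local field. III}, Izv. Math. \textbf{62} (1998), 857--900.

\bibitem{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action},
J. Algebra \textbf{15} (1970), 417--428.

\bibitem{CMNS} A. Caranti, S. Mattarei, M. F. Newman and C. M. Scoppola, \emph{Thin
groups of prime-power order and thin Lie algebras}, Quart. J. Math. Oxford \textbf{47}
(1996), 279--296.

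\bibitem{CM} P. Chr\'etien and M. Matignon, \emph{Big actions with non abelian derived
subgroup}, arXiv:1206.4467.

\bibitem{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de
corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur
un corps local, Hermann, Paris, 1984, 119--157.

\bibitem{DV} V. G. Drinfeld and S. G. Vl\u adu\c t, \emph{The number of points of an
algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\bibitem{GK} M. Giulietti and G. Korchm\'aros, \emph{Algebraic curves with a large
non-tame automorphism group fixing no point}, Trans. Amer. Math. Soc. \textbf{362}
(2010), 5983--6001.

\bibitem{GS} F. Gundlach and B. Seguin, \emph{Counting two-step nilpotent wildly ramified
extensions of function fields}, arXiv:2502.18207.

\bibitem{Ha} D. Harbater, \emph{Moduli of $p$-covers of curves}, Comm. Algebra \textbf{8}
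(1980), 1095--1122.

\bibitem{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer.
Math. Soc., 2003.

\bibitem{Kac} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge
Univ. Press, 1990.

\bibitem{KK} S. Karanikolopoulos and A. Kontogeorgis, \emph{Automorphisms of curves and
Weierstrass semigroups for Harbater--Katz--Gabber covers}, Trans. Amer. Math. Soc.
\textbf{371} (2019).

\bibitem{Kato} K. Kato, \emph{Swan conductors for characters of degree one in the
imperfect residue field case}, Contemp. Math. \textbf{83} (1989), 101--131.

\bibitem{Ka} N. M. Katz, \emph{Local-to-global extensions of representations of
fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986), no.~4, 69--106.

\bibitem{LM} C. Lehr and M. Matignon, \emph{Automorphism groups for $p$-cyclic covers of
the affine line}, Compos. Math. \textbf{141} (2005), 1213--1237.

\bibitem{MR} M. Matignon and M. Rocher, \emph{Smooth curves having a large automorphism
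$p$-group in characteristic $p>0$}, Algebra Number Theory \textbf{2} (2008), 887--926.

\bibitem{Na} S. Nakajima, \emph{$p$-ranks and automorphism groups of algebraic curves},
Trans. Amer. Math. Soc. \textbf{303} (1987), 595--607.

\bibitem{No} M. V. Nori, \emph{Unramified coverings of the affine line in positive
characteristic}, in: Algebraic geometry and its applications, Springer, 1994, 209--212.

\bibitem{Ro} M. Rocher, \emph{Large $p$-groups actions with $|G|/g^2\ge4/(p^2-1)^2$},
arXiv:0804.3494.

\bibitem{Se} J.-P. Serre, \emph{Local fields}, Grad. Texts in Math. 67, Springer, 1979.

\bibitem{St} H. Stichtenoth, \emph{\"Uber die Automorphismengruppe eines algebraischen
Funktionenk\"orpers von Primzahlcharakteristik. I, II}, Arch. Math. \textbf{24} (1973),
527--544, 615--631.

\bibitem{SXX} H. Stichtenoth, C. Xing and Z. Xing, \emph{On solvable automorphism groups
of function fields over finite fields}, arXiv:2610.16751.

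\bibitem{Ta} S. Tafazolian, \emph{Sharp bounds and gap phenomena for large $p$-subgroups
of automorphism groups of curves}, arXiv:2610.05539.

\end{thebibliography}
\end{document}
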